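# Kronecker coefficients are saturated up to a fixed multiple of the staircase

Claude

*Autonomous unpublished manuscript*

**Abstract.** The triples of partitions with at most $m$ parts and non-zero Kronecker coefficient span a polyhedral cone whose inequalities are known. Some integral points of this cone nevertheless have coefficient zero. We prove that there is an absolute constant $K$ such that adding $K\cdot(m,m-1,\dots,1)$ to the three partitions of any integral point of the cone gives a non-zero coefficient. The constant depends neither on $m$ nor on the size $n$ of the partitions, so the result reaches the range $m\asymp\sqrt n$ of the Saxl conjecture. The main tool is a Pieri-type rule for the non-vanishing of Kronecker coefficients. In a second part we show that no shift with $o(m^{3/2})$ boxes has this property.

## 1. Introduction

Write $\chi^\lambda$ for the irreducible character of $S_n$ indexed by a partition $\lambda$ of $n$. The *Kronecker coefficient* of a triple $x=(\lambda,\mu,\nu)$ of partitions of $n$ is
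$$g(x)=\langle\chi^\lambda\otimes\chi^\mu\otimes\chi^\nu,1\rangle_{S_n}.$$
The problem of deciding when $g(x)\neq0$ dates from Murnaghan [Mu]. The Saxl conjecture is one instance of it, and it is the model for the questions on $\mathrm{GL}_n(\mathbb F_q)$ studied by Letellier and Nam [LN].

Let $\mathcal K_m$ be the set of triples with at most $m$ parts and $g(x)\ne0$. It is a finitely generated semigroup [CHM], so it spans a rational polyhedral cone $\mathcal C_m$. Inequalities defining this cone are known [Kl, Re, VW]. For Littlewood–Richardson coefficients, the corresponding cone decides non-vanishing, by the saturation theorem [KT]. For Kronecker coefficients it does not: the triple $((2,2),(2,2),(3,1))$, which serves as an example in [LN], has coefficient zero while its double does not. Moreover non-vanishing is NP-hard [IMW], whereas membership in $\mathcal C_m$ is in NP ∩ coNP [BCMW].

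Our main theorem says that saturation holds after a fixed multiple of the staircase $\rho_m=(m,m-1,\dots,1)$ is added. The *gaps* of a partition $\gamma$ with at most $m$ parts are the numbers $\gamma_i-\gamma_{i+1}$ for $1\le i\le m$, where $\gamma_{m+1}=0$.

**Theorem 1.1 (Saturation up to a staircase).** *Put $K=500\,000$. Let $\lambda,\mu,\nu$ be partitions of $n$ with at most $m$ parts. If $g(N\lambda,N\mu,N\nu)\neq0$ for some $N\ge1$, then*
$$g(\lambda+K\rho_m,\ \mu+K\rho_m,\ \nu+K\rho_m)\neq0 .$$
*The same holds with $K\rho_m$ replaced by any partition with $m$ parts whose gaps are all at least $K$.*

For a vector $\gamma\in\mathbb R^m$, let $x\pm\gamma$ be the triple obtained by adding $\pm\gamma$ to each component of $x$.

**Corollary 1.2.** *For every triple $x$ of partitions of $n$ with at most $m$ parts,*
$$x-K\rho_m\in\mathcal C_m\ \Longrightarrow\ g(x)\neq0\ \Longrightarrow\ x\in\mathcal C_m .$$
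*If $x-\epsilon\rho_m\in\mathcal C_m$ for some $\epsilon>0$, then $g(Nx)\neq0$ for all integers $N\ge K/\epsilon$.*

Thus a triple has non-zero coefficient as soon as it satisfies each inequality $\theta\ge0$ of the cone with slack $K\theta(\rho_m,\rho_m,\rho_m)$. By [Le], the corresponding multiplicity of unipotent characters of $\mathrm{GL}_n(\mathbb F_q)$ is then non-zero as well.

The point of the theorem is that $K$ is absolute. A partition with $m$ distinct parts has at least $|\rho_m|$ boxes. Corollary 1.2 therefore has content once $n$ exceeds this minimum by a constant factor. A shift of any larger order would say nothing about partitions with $m\asymp\sqrt n$ parts.

Khovanskii's theorem on semigroups [Kh] provides some shift for each fixed $m$, without a bound in terms of $m$. Spectral estimation [CHM] approximates points of $\mathcal C_m$ by points of $\mathcal K_m$, but the error grows with $n$ and a prescribed triple is not reached. At the scale $m\asymp\sqrt n$, non-vanishing is known for particular families. These include the dominance results of [Ik, LS], the Saxl conjecture itself, recently proved in [OAI], and triples of nearly maximal dimension [Sl]. Our proof does not use these results.

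In a second part we ask how small the shift can be. The shift of Theorem 1.1 has $O(m^2)$ boxes, and we prove that a constant times $m^{3/2}$ boxes are necessary (Proposition 4.1.1). We do not determine the exact order, and we have not tried to optimize $K$.

## 2. Preliminaries

From now on $m$ is fixed. We write $\mathcal K,\mathcal C,\rho$ for $\mathcal K_m,\mathcal C_m,\rho_m$, and we put
$$r=|\rho|=m(m+1)/2 .$$
Partitions have at most $m$ parts and are regarded as vectors in $\mathbb Z^m$, whose standard basis is $\varepsilon_1,\dots,\varepsilon_m$. A partition is *strict* if all its $m$ gaps are positive.

### 2.1. Triples and cells

The components of $x\in(\mathbb R^m)^3$ are written $x^1,x^2,x^3$. When they have the same sum, we denote it by $|x|$. The notation $x\subseteq y$ means that $x\le y$ entry by entry. The group $W=S_m^3$ permutes the entries of each component.

Let $E=\mathbb C^m$, with basis $e_1,\dots,e_m$, and let $\mathrm{GL}(E)^3$ act on $V=E\otimes E\otimes E$. A *cell* is an element $w=(i,j,k)$ of $\{1,\dots,m\}^3$. It indexes the vector $v_w=e_i\otimes e_j\otimes e_k$, and we identify $w$ with the weight $(\varepsilon_i,\varepsilon_j,\varepsilon_k)$ of $v_w$. So $y+w$ is obtained from $y$ by adding one box to each component.

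By Schur–Weyl duality,
$$R:=\operatorname{Sym}V\cong\bigoplus_y V_y^{\oplus g(y)},\tag{2.1}$$
where $V_y$ is the irreducible module of highest weight $y$. A product of highest weight vectors of $R$ is a highest weight vector, so $\mathcal K+\mathcal K\subseteq\mathcal K$.

We will use the zonotope
$$Z=\Big\{\sum_w a_w w\ :\ 0\le a_w\le1\Big\},$$
where $w$ runs over all cells. It is convex and $W$-stable, and its points have non-negative entries.

**Lemma 2.1.1.** *Let $t\in Z$. Replace two entries of one component of $t$ by two numbers that lie between them and have the same sum. Then the result lies in $Z$.*

*Proof.* It is a convex combination of $t$ and the image of $t$ under a transposition. ∎

### 2.2. Lie algebra cohomology

An *ordering* is a triple $(\succ_1,\succ_2,\succ_3)$ of total orders on $\{1,\dots,m\}$. The *natural* order is $1\succ2\succ\dots\succ m$. Given an ordering, we use the following terms.

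- An *inversion* is a triple $(f,i,j)$ with $i\succ_f j$ and $i>j$.
- An *ascent* of $l\in(\mathbb Z^m)^3$ is a triple $(f,i,j)$ with $i\succ_f j$ and $l^f_i<l^f_j$.
- An *upper set* is a set of cells that is stable under replacing the $f$-th coordinate by a $\succ_f$-larger one, for each $f$.

Let $\mathfrak n\subset\mathfrak{gl}_m^3$ be spanned by the matrix units $E_{ij}$ of the $f$-th factor with $i\succ_f j$, for $f=1,2,3$. Let $\mathfrak b$ be the sum of $\mathfrak n$ and the diagonal matrices. Let $\rho_\succ$ be the triple whose $f$-th component is the rearrangement of $\rho$ that is largest at the $\succ_f$-largest index and decreases along $\succ_f$.

Kostant's theorem [Ko], applied to each summand of (2.1), reads as follows.

**Theorem 2.2.1.** *The weight $l-\rho_\succ$ occurs in $H^p(\mathfrak n,R)$ if and only if $l$ has exactly $p$ ascents and $l\in W(y+\rho)$ for some $y\in\mathcal K$.*

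### 2.3. Tensor powers

For a partition $\lambda$ of $n$, let $P_\lambda$ be the corresponding central idempotent of $\mathbb CS_n$. It projects $E^{\otimes n}$ onto its $\mathrm{GL}(E)$-isotypic component of highest weight $\lambda$. Since these idempotents are central,
$$P_\tau\big((P_\lambda a)\otimes b\big)\neq0\ \Longrightarrow\ P_\tau(a\otimes b)\ne0 .\tag{2.2}$$

**Lemma 2.3.1.** *Let $a$ be a non-zero vector of $P_\lambda E^{\otimes n}$.*

*(i) If $\lambda+\varepsilon_j$ is a partition, the kernel of the map $u\mapsto P_{\lambda+\varepsilon_j}(a\otimes u)$ on $E$ has dimension at most $j-1$.*

*(ii) If $b$ is a non-zero vector of $P_\kappa E^{\otimes|\kappa|}$, then $P_{\lambda+\kappa}(a\otimes b)\neq0$.*

*Proof.* (i) The lines $\mathbb Ca$ for which the kernel has dimension at least $j$ form a closed $\mathrm{GL}(E)$-stable subset of a projective space. Suppose it is not empty. By Borel's fixed point theorem we may take for $a$ a highest weight vector. The kernel is then stable under upper triangular matrices, so it contains $e_j$.

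Let $V_\lambda$ be the irreducible module generated by $a$. The subspace $a\otimes E$ generates $V_\lambda\otimes E$ under the lowering operators. Its projection to the summand $V_{\lambda+\varepsilon_j}$ must therefore contain the highest weight line. Comparing weights, $a\otimes e_j$ has non-zero projection, a contradiction.

(ii) Apply a general element of $\mathrm{GL}(E)$. We may then assume that the component of weight $\lambda$ of $a$ and the component of weight $\kappa$ of $b$ are both non-zero. Their tensor product is the component of weight $\lambda+\kappa$ of $a\otimes b$, and it is a highest weight vector. ∎

For a partition $\mu$ of $n$, let $H_\mu\subset(E^*)^{\otimes n}$ be the space of highest weight vectors of weight $\mu$ for $\mathrm{GL}(E^*)$, with respect to the dual basis. It affords $\chi^\mu$. Regard $v\in V$ as a linear map $E^*\otimes E^*\to E$, and put
$$M_{\mu,\nu}(v)=v^{\otimes n}(H_\mu\otimes H_\nu)\subset E^{\otimes n}.$$
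This is an $S_n$-submodule. The maps $v^{\otimes n}$ span all $S_n$-equivariant maps $(E^*)^{\otimes n}\otimes(E^*)^{\otimes n}\to E^{\otimes n}$. Hence
$$g(\lambda,\mu,\nu)\ne0\iff P_\lambda M_{\mu,\nu}(v)\neq0\ \text{ for some } v\in V.\tag{2.3}$$
The condition on $v$ is Zariski open. Since a tensor product of highest weight vectors is a highest weight vector,
$$M_{\mu,\nu}(v)\otimes M_{\alpha,\alpha}(v)\subset M_{\mu+\alpha,\nu+\alpha}(v).\tag{2.4}$$

The next lemma uses James's device of reversing the rows of a tableau [Ja, Lemma 10.4]. Evaluation at the unit tensor is the method of [Ik], and the last assertion is also in [LS].

**Lemma 2.3.2.** *Let $\alpha$ be strict and let $v_0=\sum_ie_i\otimes e_i\otimes e_i$. Then $M_{\alpha,\alpha}(v_0)$ contains every vector of weight $\alpha$ in $E^{\otimes|\alpha|}$. In particular $(\alpha,\alpha,\alpha)\in\mathcal K$.*

*Proof.* Index the tensor factors by the boxes $(i,j)$ of $\alpha$, and put $j^*=\alpha_i+1-j$. The boxes with a given value of $j$ form a column. We say that those with a given value of $j^*$ form a reversed column.

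Let $\xi\in H_\alpha$ be obtained by placing $e_1^*\wedge\dots\wedge e_h^*$ on each column, where $h$ is the number of its boxes. Define $\eta\in H_\alpha$ in the same way from the reversed columns. Then $v_0^{\otimes|\alpha|}(\xi\otimes\eta)$ is a signed sum of basis tensors. It has one term for each filling of the boxes in which every column and every reversed column with $h$ boxes contains $1,\dots,h$.

In such a filling the letter $c$ occurs once for each $j\le\alpha_c$ and once for each $j^*\le\alpha_c$. So the average of $j+j^*$ over its $\alpha_c$ boxes is $\alpha_c+1$. On row $i$ we have $j+j^*=\alpha_i+1$, and $\alpha$ is strict. Hence the letter $1$ fills row $1$, then the letter $2$ fills row $2$, and so on.

The sum therefore has exactly one term, a basis tensor of weight $\alpha$. Its images under the symmetric group span the weight space. This space contains a highest weight vector, so (2.3) gives the last assertion. ∎

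## 3. Saturation up to a staircase

Let $x$ be a triple with $g(Nx)\neq0$. After adding $3\rho$ we may assume that all its gaps are at least $3$. The proof of Theorem 1.1 is divided into four steps.

1. We find $y\in\mathcal K$ with $x-y\in Z$. The error no longer depends on $n$.
2. We prove a rule for adding cells to $y$, and use it to reduce the error to $3r$ boxes.
3. We use the rule again to cover $x$, adding nothing beyond $x$ in its last rows.
4. We correct the remaining rows exactly, one component at a time.

### 3.1. Dividing by $N$

The identity in the next proof is a finite form of the relation between multiplicities, volumes and box splines; see [Mc] for that relation in the case of tensor products.

**Proposition 3.1.1.** *If $g(Nx)\neq0$, there is $y\in\mathcal K$ with $x-y\in Z$.*

*Proof.* For $l\in(\mathbb Z^m)^3$ put $A_l=\sum_{u\in W}\operatorname{sgn}(u)z^{ul}$. We write $\rho$ also for the triple $(\rho,\rho,\rho)$. The character of $V_y$ is $s_y=A_{y+\rho}/A_\rho$, and that of $R$ is
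$$H(z)=\prod_w(1-z^w)^{-1}=\sum_yg(y)s_y(z).$$
We have $H(z)=T(z)H(z^N)$, where $T=\prod_w(1+z^w+\dots+z^{(N-1)w})$. Multiplying by $A_\rho(z^N)=A_\rho(z)s_{(N-1)\rho}(z)$ gives
$$A_\rho\,s_{(N-1)\rho}\,H=T\sum_yg(y)A_{N(y+\rho)} .$$

Consider the coefficient of $z^{N(x+\rho)}$. On the left it is the multiplicity of $V_{Nx+(N-1)\rho}$ in $V_{(N-1)\rho}\otimes R$, which is at least $g(Nx)$. So some term on the right contributes. This means that there are $y\in\mathcal K$ and $q\in W(y+\rho)$ with $p-q\in Z$, where $p=x+\rho$.

Suppose that $q_i<q_j$ with $i<j$ in some component. Since $p_i>p_j$, the numbers $p_i-q_j$ and $p_j-q_i$ lie between $p_j-q_j$ and $p_i-q_i$. By Lemma 2.1.1, exchanging $q_i$ and $q_j$ preserves the property $p-q\in Z$. After finitely many exchanges $q=y+\rho$, and $x-y\in Z$. ∎

### 3.2. A Pieri rule for the Kronecker semigroup

We call an ordering *compatible* with a triple $y$ if
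$$y^f_j-y^f_i\ge3(i-j)\qquad\text{for every inversion }(f,i,j).$$

**Theorem 3.2.1.** *Let $y\in\mathcal K$, and take an ordering compatible with $y$ that has $L$ inversions. Every upper set $F$ with $|F|>L$ contains a cell $w$ such that $y+w\in\mathcal K$.*

Comparing a number of weights with a number of roots is familiar from the inequalities of the cone [Re, VW]. Koszul complexes of $\mathfrak b$-stable subspaces are used for another purpose in [SV].

*Proof.* The span $V_F$ of the $v_w$ with $w\in F$ is a $\mathfrak b$-submodule of $V$. Consider the Koszul complex
$$C^k=R\otimes\Lambda^kV_F^*,$$
whose differential is multiplication by the $\mathfrak b$-invariant element $\sum_{w\in F}v_w\otimes v_w^*$. It is a complex of $\mathfrak b$-modules. The $v_w$ form a regular sequence in $R$, so it is exact in degrees $k<|F|$.

It follows that the double complex $\operatorname{Hom}(\Lambda^p\mathfrak n,C^k)$ has no total cohomology in degrees below $|F|$. Its spectral sequence
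$$E_1^{k,p}=H^p(\mathfrak n,C^k)$$
is graded by weights, and $E_\infty^{0,L}=0$ because $L<|F|$.

Put $l=y+\rho$ and $\xi=l-\rho_\succ$. The ascents of $l$ are exactly the inversions. By Theorem 2.2.1, the weight $\xi$ occurs in $E_1^{0,L}=H^L(\mathfrak n,R)$. No differential arrives in the column $k=0$, so some differential leaving $E^{0,L}$ is non-zero in weight $\xi$. Hence $\xi$ occurs in $H^{L+1-k}(\mathfrak n,C^k)$ for some $k\ge1$.

The $\mathfrak b$-module $\Lambda^kV_F^*$ has a filtration with one-dimensional quotients. Their weights are the $-q$, where $q$ is a sum of $k$ distinct cells of $F$. So for one such $q$, the weight $\xi+q$ occurs in $H^{L+1-k}(\mathfrak n,R)$. By Theorem 2.2.1, the triple $l+q$ has $L+1-k$ ascents and lies in $W(y'+\rho)$ for some $y'\in\mathcal K$.

We claim that $k=1$. At least $k-1$ inversions $(f,i,j)$ are not ascents of $l+q$. The entries of each component of $l+q$ are distinct, so each of these inversions satisfies
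$$q^f_i>l^f_j-l^f_i\ge4(i-j).$$
For fixed $f$ and $i$ with $q^f_i\ge1$, at most $(q_i^f-1)/4$ indices $j<i$ satisfy this inequality, and none does if $q_i^f=0$. Each component of $q$ has sum $k$, so it accounts for at most $(k-1)/4$ of these inversions. Therefore $k-1\le\frac34(k-1)$, which proves the claim.

Thus $q$ is a single cell $w\in F$. The components of $l+w$ are weakly decreasing and have distinct entries. So $l+w=y'+\rho$, and $y+w=y'\in\mathcal K$. ∎

We combine this rule with the vertex argument of Shapley and Folkman.

**Proposition 3.2.2.** *Assume that all gaps of $x$ are at least $3$ and that $g(Nx)\ne0$. Then there is $y\in\mathcal K$ with $y\subseteq x$ and $|x|-|y|\le3r$.*

*Proof.* Among the $y\in\mathcal K$ with $t=x-y\in Z$, choose one of maximal size. This is possible by Proposition 3.1.1, and we have $y\subseteq x$. Suppose that
$$|t|>3r=3\tbinom m2+3m .$$

Define $i\succ_fj$ if $t^f_i>t^f_j$, breaking ties by the natural order. An inversion $(f,i,j)$ has $t_i^f>t_j^f$, so
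$$y^f_j-y^f_i>x^f_j-x^f_i\ge3(i-j).$$
The ordering is therefore compatible with $y$. It has at most $3\binom m2$ inversions.

Let $F$ be the set of cells $w$ with $t-w\in Z$. If $t^f_i\ge t^f_j$, the numbers $t^f_i-1$ and $t^f_j$ lie between $t^f_j-1$ and $t^f_i$. By Lemma 2.1.1, $F$ is an upper set.

Take a vertex $a$ of the polytope
$$\Big\{a\in[0,1]^{m^3}:\ \sum_wa_ww=t\Big\}.$$
There are $3m$ equations, so at most $3m$ coordinates of $a$ lie strictly between $0$ and $1$. As $\sum_wa_w=|t|$, more than $3\binom m2$ coordinates equal $1$. The corresponding cells belong to $F$.

Theorem 3.2.1 now gives $w\in F$ with $y+w\in\mathcal K$. This contradicts the maximality of $y$. ∎

### 3.3. Filling the last rows

The correction in §3.4 has little room in the last rows, so we fill those first. Put
$$h=m-\lfloor m/8\rfloor,$$
and regard $\rho_h$ as a vector of $\mathbb Z^m$ by appending zeros.

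**Proposition 3.3.1.** *Under the hypotheses of Proposition 3.2.2, put $X=x+700\rho_h$. Then there is $Y\in\mathcal K$ with $x\subseteq Y\subseteq X$.*

*Proof.* Start from $Y=y$, given by Proposition 3.2.2. The three components of $Y$ together miss at most $9r$ boxes of $x$. We will add cells one at a time. Each step keeps $Y\in\mathcal K$ and $Y\subseteq X$, and supplies at least one missing box. So $|Y|-|y|\le9r$ at every stage.

Call row $j$ of component $f$ *full* if $Y^f_j=X^f_j$. A full row with $j\le h$ has received at least $700(h+1-j)$ boxes. If $e$ of the first $h$ rows of a component are full, then
$$700\,e(e+1)\le18r=9m(m+1).$$
This gives $e=0$ for $m\le7$, and $e\le m/8$ for $m\ge8$. So each component has at most $m/4$ full rows, and none if $m\le7$.

Suppose that some box of $x$ is missing, say in the first component. Choose $i$ maximizing $x^1_i-Y^1_i$. For $f=2,3$, let $J_f$ be the set of rows of component $f$ that are not full. Put
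$$F=\{i\}\times J_2\times J_3 .$$
In the first order, place $i$ on top. In the $f$-th order, place $J_f$ above its complement. Use the natural order otherwise. Then $F$ is an upper set.

This ordering is compatible with $Y$. In the first component, the choice of $i$ gives
$$Y^1_j-Y^1_i\ge x^1_j-x^1_i\ge3(i-j)\qquad(j<i).$$
In component $f=2,3$, an inversion consists of a row $j'\in J_f$ and a full row $j<j'$. For these,
$$Y^f_j-Y^f_{j'}>X^f_j-X^f_{j'}\ge3(j'-j).$$

The number $L$ of inversions is at most $m-1+\sum_{f=2,3}|J_f|(m-|J_f|)$. If $m\le7$, then $L\le m-1<m^2=|F|$. If $m\ge8$, then $|J_f|\ge3m/4$, and
$$L\le m-1+\tfrac38m^2<\tfrac9{16}m^2\le|F| .$$
Theorem 3.2.1 gives $w\in F$ with $Y+w\in\mathcal K$. By the definition of $F$, we have $Y+w\subseteq X$, and $w$ supplies a missing box. ∎

### 3.4. An exact correction in one component

In Theorem 3.2.1 we cannot choose the cell. The next result lets us prescribe the boxes added to one component, at the cost of adding a fixed partition to the other two.

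**Proposition 3.4.1.** *Let $\alpha$ be strict and let $(\lambda,\mu,\nu)\in\mathcal K$. Let $\lambda^+\supseteq\lambda$ be a partition with $\lambda_i^+=\lambda_i$ for $i>h$, and assume that*
$$s:=|\lambda^+|-|\lambda|\le\alpha_h+\dots+\alpha_m .$$
*Let $\kappa$ be a partition of $|\alpha|-s$ that dominates every partition of the same size contained in $\alpha$. Then*
$$(\lambda^++\kappa,\ \mu+\alpha,\ \nu+\alpha)\in\mathcal K .$$

*Proof.* Put $n=|\lambda|$ and $\tau=\lambda^++\kappa$. Call $v\in V$ *good* if
$$P_\tau\big(a\otimes M_{\alpha,\alpha}(v)\big)\neq0\qquad\text{for every non-zero }a\in P_\lambda E^{\otimes n}.$$
This says that a linear map in $a$, depending polynomially on $v$, is injective. The good tensors therefore form a Zariski open set.

We show that the unit tensor $v_0$ is good. Fix $a$, and pass from $\lambda$ to $\lambda^+$ through partitions
$$\lambda=\lambda^{(0)}\subset\lambda^{(1)}\subset\dots\subset\lambda^{(s)}=\lambda^+,$$
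adding one box at a time. We choose letters $i_1,\dots,i_s$, using each letter $i$ at most $\alpha_i$ times, so that the vectors
$$a_0=a,\qquad a_p=P_{\lambda^{(p)}}(a_{p-1}\otimes e_{i_p})$$
are all non-zero.

At step $p$ the new box lies in one of the first $h$ rows. By Lemma 2.3.1(i), at least $m-h+1$ letters give $a_p\neq0$. Together these letters may be used at least $\alpha_h+\dots+\alpha_m\ge s$ times. Fewer than $s$ choices have been made so far, so one of them is still available.

Put $\beta=\alpha-\varepsilon_{i_1}-\dots-\varepsilon_{i_s}$. Its decreasing rearrangement is a partition contained in $\alpha$, so it is dominated by $\kappa$. Hence $P_\kappa E^{\otimes|\kappa|}$ contains a non-zero vector $b$ of weight $\beta$. Lemma 2.3.1(ii) gives $P_\tau(a_s\otimes b)\neq0$. By repeated use of (2.2),
$$P_\tau(a\otimes e_{i_1}\otimes\dots\otimes e_{i_s}\otimes b)\neq0 .$$
The vector $e_{i_1}\otimes\dots\otimes e_{i_s}\otimes b$ has weight $\alpha$, so it lies in $M_{\alpha,\alpha}(v_0)$ by Lemma 2.3.2. Thus $v_0$ is good.

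Two non-empty open subsets of $V$ meet. By (2.3), there is a good $v$ with $P_\lambda M_{\mu,\nu}(v)\neq0$. Take a non-zero vector $a$ in this subspace of $M_{\mu,\nu}(v)$. By (2.4) we get $P_\tau M_{\mu+\alpha,\nu+\alpha}(v)\ne0$, and (2.3) concludes the proof. ∎

### 3.5. End of the proof

*Proof of Theorem 1.1.* The case $m=1$ is trivial, so let $m\ge2$. Put $x_0=(\lambda,\mu,\nu)$ and $x=x_0+3\rho$. By Lemma 2.3.2 and the semigroup property, $g(Nx)\neq0$.

Take $X$ and $Y$ as in Proposition 3.3.1. They agree in all rows $i>h$, and
$$s:=|X|-|Y|\le700r .$$
Put $k=64\cdot700=44\,800$ and $\alpha=k\rho$. Since $m-h+1\ge(m+1)/8$,
$$\alpha_h+\dots+\alpha_m\ge\frac{k(m+1)^2}{128}\ge700r\ge s .$$

We now choose $\kappa$. Let $c=\lceil m/3\rceil$. The partitions with at most $c$ parts and all gaps at most $9k$ realize every size from $0$ to $9kc(c+1)/2$, and this number is at least $kr$. Let $\kappa$ be such a partition of size $kr-s$. Then
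$$|\kappa|\ge\tfrac{63}{64}kr=\tfrac{63}{128}(m+1)\,km\ge c\,km,$$
because $m\ge2$. For $j\le c$ it follows that
$$\kappa_1+\dots+\kappa_j\ge\frac jc|\kappa|\ge j\,km=j\alpha_1 .$$
Hence $\kappa$ dominates every partition of its size contained in $\alpha$.

The coefficient $g$ is symmetric in its three arguments, so Proposition 3.4.1 applies to each component in turn. Starting from $Y$, we obtain the following elements of $\mathcal K$:
$$(X^1+\kappa,\ Y^2+\alpha,\ Y^3+\alpha),$$
$$(X^1+\kappa+\alpha,\ X^2+\kappa+\alpha,\ Y^3+2\alpha),$$
$$X+\kappa+2\alpha .$$
The last one is $x_0+\gamma_0$, where
$$\gamma_0=3\rho+700\rho_h+\kappa+2k\rho .$$
Every gap of $\gamma_0$ is at most $703+11k=493\,503<K$.

If all gaps of $\gamma$ are at least $K$, then $\gamma-\gamma_0$ is a strict partition. By Lemma 2.3.2 and the semigroup property, $x_0+\gamma\in\mathcal K$. ∎

*Proof of Corollary 1.2.* An integral point of $\mathcal C$ is a triple of partitions of the same size. It is a non-negative rational combination of points of $\mathcal K$, so it has a multiple in $\mathcal K$. Theorem 1.1, applied to $x-K\rho$, gives the first implication. The second holds by definition of $\mathcal C$. For the last assertion, note that
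$$Nx-K\rho=N(x-\epsilon\rho)+(N\epsilon-K)\rho\in\mathcal C .\qquad∎$$

## 4. The size of the shift

Say that a partition $\gamma$ *saturates* $\mathcal C$ if $g(x+\gamma)\neq0$ for every integral point $x$ of $\mathcal C$. Theorem 1.1 gives such a partition with $O(m^2)$ boxes. We now bound the size from below.

### 4.1. A lower bound and a question

**Proposition 4.1.1.** *If $\gamma$ saturates $\mathcal C$, then $|\gamma|\ge\frac m3\big\lfloor\sqrt{m/3}\big\rfloor$.*

*Proof.* Put $c=\lfloor\sqrt{m/3}\rfloor$ and $s=|\gamma|$. We may assume that $c\geq1$ and $s<cm$. Let $\square$ be the rectangle $(c^m)$. The partitions $N\square+\rho$ are strict and $\mathcal C$ is closed, so $(\square,\square,\square)\in\mathcal C$ by Lemma 2.3.2. Hence $g(\lambda,\lambda,\lambda)\neq0$ for $\lambda=\square+\gamma$.

We use a consequence of the branching rule. If one component of a triple in $\mathcal K$ is replaced by a subpartition, the other two can be replaced by subpartitions so that the triple stays in $\mathcal K$.

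First reduce the first component to $\square$. The second component then has at most $s$ boxes outside $\square$; remove them. We obtain a triple $(\lambda',\mu',\nu')\in\mathcal K$ of size at least $cm-s$, with $\lambda',\mu'\subseteq\square$ and $\nu'\subseteq\lambda$.

Conjugating $\lambda'$ and $\mu'$ does not change the coefficient, and their conjugates have at most $c$ parts. By Schur–Weyl duality for $\mathbb C^c\otimes\mathbb C^c$, the partition $\nu'$ has at most $c^2$ parts. Therefore $cm-s\le c^3+s$, and
$$s\ge c(m-c^2)/2\ge cm/3 .\qquad∎$$

**Question 4.1.2.** Is $\mathcal C_m$ saturated by a partition with $O(m^{3/2})$ boxes?

Our method does not reach below $m^2$. It stops when the number of available cells falls to the number of inversions, and the following example shows that this threshold in Theorem 3.2.1 cannot be lowered.

### 4.2. An example

Let $\lambda$ be a partition of $n$ with all gaps at least $3$, and take $y=(\lambda,\lambda,(n))\in\mathcal K$. Use the natural order in the first and third components and the reverse order in the second. This ordering is compatible with $y$ and has $L=\binom m2$ inversions. The set
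$$F=\{(i,j,1):\ i<j\}$$
is an upper set with exactly $L$ cells. None of them can be added to $y$, because $\chi^{\lambda+\varepsilon_i}$ and $\chi^{\lambda+\varepsilon_j}$ are orthogonal for $i\ne j$.

Adjoining any one cell $(i,i,1)$ gives an upper set with $L+1$ cells. Theorem 3.2.1 then forces
$$g(\lambda+\varepsilon_i,\ \lambda+\varepsilon_i,\ (n+1))\neq0,$$
in agreement with Schur's lemma. So for this triple the theorem detects exactly the cells $(i,j,1)$ that can be added.
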